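\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\half}{\frac12}
\newcommand{\eps}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\EE}{\mathcal E}
\newcommand{\BB}{\mathcal B}
\newcommand{\TT}{\mathcal T}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}{Remark}[section]

\title[Continuation for the Einstein equations]{The second fundamental form and continuation for the Einstein equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The vacuum Einstein equations are considered in constant mean curvature gauge, on a compact manifold of any dimension $n\geq3$. We prove that a smooth solution extends past a time $t_*\neq0$ whenever the supremum norm of the second fundamental form is integrable up to $t_*$. Nothing is assumed about the Lapse, the spatial derivatives of the metric, or the topology.

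In $3+1$ dimensions this removes the Lapse from the criteria of Klainerman--Rodnianski and Wang. It also sharpens the continuation principle of Andersson and Moncrief in spatial harmonic coordinates.
\end{abstract}
\maketitle

\section{Introduction}
To apply a local existence theorem to large data, one needs a continuation principle, which names the quantities that must diverge when a solution breaks down. For the Einstein equations such a principle depends on the gauge, and one would like it to involve as little of the geometry as possible.

Andersson and Moncrief \cite{AM} proved local well--posedness in the constant mean curvature (CMC) gauge with spatial harmonic coordinates. When the background metric is negatively curved, their solution continues to all negative mean curvatures unless the spacetime metric degenerates, or its first spatial derivatives or the second fundamental form $k$ become unbounded. In $3+1$ dimensions the regularity required of the data was later lowered by Wang \cite{Wrough}.

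There are also criteria in $3+1$ dimensions which do not refer to spatial coordinates. Anderson \cite{An} showed that a CMC foliation continues while the spacetime curvature is bounded. Klainerman and Rodnianski \cite{KR} showed that it is enough to bound $k$ and $\nabla\log N$, where $N$ is the Lapse. The strongest criterion of this kind known to us is due to Wang \cite{W}, and requires
\begin{equation}\label{eq:wang}
\int_{t_0}^{t_*}\big(\|k\|_{L^\infty}+\|\nabla\log N\|_{L^\infty}\big)\,dt<\infty .
\end{equation}
These two results rest on a parametrix along null cones which is special to $3+1$ dimensions. For variants, all of which retain $\nabla\log N$, see \cite{Sh,Pa,VM}. At the end of their introduction, Klainerman and Rodnianski raise the possibility of replacing $\nabla\log N$ by a pointwise bound on $N$, with $\|k\|_{L^\infty}$ bounded or square integrable in time.

In this paper we show that the second term in \eqref{eq:wang} can be dropped altogether, and that the resulting criterion holds in all dimensions $n\geq3$. The proof uses energy estimates and elliptic theory, and null cones play no role in it.

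\subsection{The Einstein equations in CMC gauge}
Let $M$ be a compact connected $C^\infty$ manifold without boundary, of dimension $n\geq3$. Taking the mean curvature as time and the Shift to be zero, the spacetime metric is $\bar g=-N^2dt^2+g$. The vacuum equations consist of the evolution equations
\begin{subequations}\label{eq:evol}
\begin{align}
\partial_tg_{ij}&=-2Nk_{ij},\label{eq:evol-g}\\
\partial_tk_{ij}&=-\nabla_i\nabla_jN+N(R_{ij}+\tr k\,k_{ij}-2k_{il}k^l_{\ j}),\label{eq:evol-k}
\end{align}
\end{subequations}
the constraint and gauge conditions
\begin{equation}\label{eq:constr}
R=|k|^2-t^2,\qquad\nabla^jk_{ij}=0,\qquad\tr k=t,
\end{equation}
and the Lapse equation
\begin{equation}\label{eq:lapse}
-\Delta N+|k|^2N=1 .
\end{equation}
We write $\|\cdot\|_q$ for the $L^q$ norm on $(M,g(t))$. The maximum principle gives
\begin{equation}\label{eq:maxprin}
\|k\|_\infty^{-2}\leq N\leq n/t^2 .
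\end{equation}

\begin{thm}\label{thm:main}
Let $(g,k,N)$ be a smooth solution of \eqref{eq:evol}--\eqref{eq:lapse} on $[t_0,t_*)\times M$, where $t_*$ is finite and nonzero. If
\begin{equation}\label{eq:hyp}
\int_{t_0}^{t_*}\|k(t)\|_\infty\,dt<\infty,
\end{equation}
then the solution extends smoothly to $[t_0,t_*+\delta)\times M$ for some $\delta>0$.
\end{thm}

\begin{remark}
The integral in \eqref{eq:hyp} is scale invariant. By \eqref{eq:constr} it is finite exactly when $\int\|R\|_\infty^{1/2}dt$ is finite, so a breakdown is always detected by the scalar curvature of the slices. The symmetry $(t,k)\mapsto(-t,-k)$ gives the corresponding result towards the past. The theorem concerns smooth solutions, and does not lower the regularity threshold for local existence.
\end{remark}

The proof combines two estimates for a high order energy $\EE$,
\[
|\partial_t\EE|\leq C(\|k\|_\infty+\|\nabla N\|_\infty)\EE,\qquad
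\|\nabla N\|_\infty\leq C\|k\|_\infty(\log\EE)^{1/2},
\]
which are proved in sections \ref{sec:energy} and \ref{sec:lapse}. Both exploit the fact that the Ricci tensor, on which we have no hypothesis, is essentially the time derivative of $k$.

Several ideas are borrowed. Closing the argument with a logarithmic estimate follows Beale, Kato and Majda \cite{BKM}. Correcting an energy by cubic terms is the normal form method, cf.\ \cite{Sha,HITW}, and energies built from a Lichnerowicz operator appear in \cite{AM2}. Excluding curvature concentration by $C^0$ control of the metric is in the spirit of \v Se\v sum's theorem for the Ricci flow \cite{Se}. Monotonicity formulas based on a Green function are familiar under Ricci curvature bounds \cite{Co}, and Green functions are used to compare $C^0$ close metrics in \cite{MY}.

\section{Interpolation inequalities}\label{sec:interp}
In sections \ref{sec:interp}--\ref{sec:lapse} we fix a solution as in Theorem \ref{thm:main}. After increasing $t_0$ we may assume $0\notin[t_0,t_*]$. Then $N\leq N_0$ for a constant $N_0$, and $\|k\|_\infty\geq|t|/\sqrt n$ is bounded away from zero. Constants may depend on the solution, but never on $t$.

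By \eqref{eq:evol-g} and \eqref{eq:hyp}, the metrics $g(t)$ are uniformly equivalent, and converge uniformly to a continuous metric as $t\nearrow t_*$. Thus the scalar Sobolev inequalities hold uniformly, and metric balls of radius $r$ have volume at most $Cr^n$.

Let $B_r$ denote the Euclidean ball about the origin. Using normal coordinates for a smooth approximation of the limit metric, we find for each $\eps\in(0,\half)$ numbers $r_\eps\leq1$ and $t_\eps<t_*$ with the following property. Every point of $M$ is the center of a time independent chart onto $B_{r_\eps}$ in which, for $t\geq t_\eps$,
\begin{equation}\label{eq:close}
(1-\eps)\delta_{ij}\leq g_{ij}\leq(1+\eps)\delta_{ij} .
\end{equation}

Fix an integer $m\geq n$. Let $\Rm$ be the Riemann tensor of $g$, and set
\begin{gather*}
p=2m+4,\qquad Z=\nabla N,\qquad\beta=\|k\|_\infty+\|Z\|_\infty,\\
E=1+\|\nabla^m\Rm\|_2^2+\|\nabla^{m+1}k\|_2^2 .
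\end{gather*}
We write $f=o(E)$ if for each $\eta>0$ there is a $C_\eta$ such that $|f|\leq\eta E+C_\eta$ on $[t_0,t_*)$.

\subsection{The curvature}
We first show that $\Rm$ interpolates like the second derivative of a uniformly small quantity.

\begin{lemma}\label{lem:local}
For each $A>0$ there is an $\eps>0$ such that any smooth metric on $B_{1/4}$ which satisfies \eqref{eq:close}, $|\Rm|\leq4$ and $|\Rm|(0)=1$ has $\int_{B_{1/4}}|\nabla^m\Rm|^2\geq A$.
\end{lemma}
\begin{proof}
Suppose $g_i$ are counterexamples with $\eps_i\to0$. Along a unit speed geodesic defined on $[-\frac1{32},\frac1{32}]$, let $f$ be the components of $\Rm$ in a parallel frame. Since $|f|\leq4$, the one dimensional Gagliardo--Nirenberg inequality gives
\[
\int|f'|^{2m}\leq C\Big(1+\int|f^{(m)}|^2\Big).
\]
Integrate this over all initial unit vectors based within distance $\frac1{16}$ of the origin. The geodesic flow preserves the Liouville measure, so we obtain a uniform $L^{2m}$ bound for $\nabla\Rm$ within distance $\frac1{32}$ of the origin.

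The curvature bound and \eqref{eq:close} bound the injectivity radius near the origin from below \cite{CGT}. Hence there are harmonic coordinates on a ball of fixed size in which $g_i$ is uniformly positive and bounded in $W^{2,q}$ for all $q<\infty$, cf.\ \cite{An90}. In these coordinates $\Rm$ is bounded in $W^{1,2m}$, and $2m>n$. A subsequence therefore converges in $C^{1}$ and weakly in $W^{2,q}$ to a metric $g_\infty$, with uniform convergence of the curvatures. In particular $|\Rm(g_\infty)|(0)=1$.

On the other hand, by \eqref{eq:close} the original coordinates subconverge, near the origin, to a distance preserving map $y$ from $g_\infty$ to Euclidean space. Such a map is a $C^2$ isometry \cite{Ta}. The forms $dy^j$ are then a parallel coframe, so $g_\infty$ is flat. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:curv}
$\int_M|\Rm|^{m+2}\mu_g=o(E)$.
\end{lemma}
\begin{proof}
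Given $A$, take $\eps$ from Lemma \ref{lem:local}. The integral is bounded for $t\leq t_\eps$, so let $t\geq t_\eps$. We may assume $\Rm\not\equiv0$. Put
\[
r(x)=|\Rm(x)|^{-1/2},\qquad\rho(z)=\inf_{y}\big(d(z,y)+r(y)\big)>0 .
\]
Let $x$ be a point with $r(x)\leq r_\eps$. If some point within distance $r(x)$ of $x$ has $r<r(x)/2$, move to that point and repeat. Since $\Rm$ is bounded on $M_t$, the process stops at a point $y$ such that
\[
r(y)\leq r(x),\qquad d(x,y)\leq2r(x),\qquad r(y')\geq r(y)/2\ \text{ if }d(y,y')\leq r(y).
\]
Let $\Omega$ be the metric ball of radius $r(y)/2$ about $y$. Lemma \ref{lem:local}, rescaled by $r(y)$, gives $\int_\Omega|\nabla^m\Rm|^2\geq A\,r(y)^{n-p}$. For $z\in\Omega$ we have $\rho(z)\geq r(y)/2$ and $\rho(z)+d(x,z)\leq4r(x)$. As $p>n$, it follows that
\[
|\Rm(x)|^{m+2}=r(x)^{-p}\leq\frac CA\int_M\frac{\rho(z)^{p-n}}{(\rho(z)+d(x,z))^p}\,|\nabla^m\Rm|^2(z)\,\mu_g(z).
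\]
By the volume bound for balls, the integral of the kernel over $x$ is bounded independently of $z$ and $A$. Thus $\int|\Rm|^{m+2}\leq CA^{-1}E+Cr_\eps^{-p}$, and $A$ was arbitrary.
\end{proof}

\subsection{Products}
We use Hamilton's inequality \cite[\S12]{Ha}. If $2\leq q_j\leq\infty$ and $1/q_j$ is affine in $j$, then for any tensor $F$,
\begin{equation}\label{eq:ham}
\|\nabla^jF\|_{q_j}\leq C\|F\|_{q_0}^{1-j/l}\|\nabla^lF\|_{q_l}^{j/l},\qquad0\leq j\leq l,
\end{equation}
with $C$ independent of the metric.

\begin{definition}
A {\bf factor} is one of the tensors $\nabla^jZ$, $\nabla^jk$, $\nabla^j\Rm$. Their {\bf weights} are $j$, $j+1$ and $j+2$, respectively. A {\bf monomial} is a constant multiple of a complete contraction of a product of factors, and its weight is the sum of their weights.
\end{definition}

The following rule will be used repeatedly.
\begin{enumerate}
\item[(P)] Suppose a monomial has weight $p$, or has weight $p+1$ and at least three factors of positive weight. Then its integral is a sum of integrals of monomials of the same weight, with the same number and kinds of factors, in which every factor has weight at most $m+2$.
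\end{enumerate}
Indeed, if one factor has weight at least $m+3$, then each of the others has weight at most $m+1$. We move one derivative off the large factor by partial integration, and repeat.

\begin{lemma}\label{lem:interp}
The following estimates hold.
\begin{enumerate}
\item[(a)] If $F$ is a $k$--factor or curvature factor of weight $w\leq m+2$, then $\int|F|^{p/w}\leq CE$. If $w<m+2$, then $\int|F|^{p/w}=o(E)$.
\item[(b)] For $0\leq j\leq m+1$ and $0\leq\sigma\leq1-\frac j{m+1}$,
\[
\|\nabla^jk\|_{p/(j+1-\sigma)}\leq C\|k\|_\infty^\sigma E^{(j+1-\sigma)/p}.
\]
\item[(c)] For $0\leq j\leq m+2$, $\|\nabla^jZ\|_{p/j}\leq C\beta E^{j/p}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:curv} and the identity $|k|^2=R+t^2$, both $\int|\Rm|^{p/2}$ and $\int|k|^p$ are $o(E)$. Applying \eqref{eq:ham} with $q_l=2$ gives (a).

In (b), the case $\sigma=0$ is (a), and the case $\sigma=1-\frac j{m+1}$ is \eqref{eq:ham} with $q_0=\infty$. The remaining cases follow from H\"older's inequality.

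For (c), let $Q=E+\beta^{-2}\|\nabla^{m+2}Z\|_2^2$. By \eqref{eq:ham}, $\|\nabla^jZ\|_{p/j}\leq C\beta Q^{j/p}$, so it suffices to prove $Q\leq CE$. Integrating by parts and commuting derivatives,
\[
\|\nabla^{m+2}Z\|_2^2-\|\nabla^{m+1}\Delta N\|_2^2
\]
is a sum of integrals of monomials of weight $p$, with two $Z$--factors and at least one curvature factor. By (P), (a) and H\"older's inequality, these are bounded by $C\beta^2Q^{1-2/p}E^{2/p}$.

By \eqref{eq:lapse}, $\nabla^{m+1}\Delta N$ is a sum of contractions
\[
N\nabla^ik*\nabla^jk\quad(i+j=m+1),\qquad\nabla^lZ*\nabla^ik*\nabla^jk\quad(l+i+j=m).
\]
The first are bounded in $L^2$ by $C\|k\|_\infty E^{1/2}$ using (b), and the second by $C\beta Q^{m/p}E^{2/p}$ using (a). Since $E\leq Q$, we arrive at $Q\leq CQ^{1-2/p}E^{2/p}$.
\end{proof}

\begin{lemma}\label{lem:small}
The integral of a monomial of weight $p$, with at least three factors and no $Z$--factor, is $o(E)$.
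\end{lemma}
\begin{proof}
Apply (P). Since $p=2(m+2)$, some factor then has weight less than $m+2$. Now use H\"older's inequality and Lemma \ref{lem:interp}(a).
\end{proof}

\begin{definition}
An expression is {\bf tame} if it is a finite sum of terms of the following types:
\begin{enumerate}
\item[I.] $\int P\mu_g$, where $P$ is a monomial of weight $p$ with exactly one $Z$--factor;
\item[II.] $\int NP\mu_g$, where $P$ is a monomial of weight $p+1$ with at least three $k$--factors and no $Z$--factor.
\end{enumerate}
We write $\equiv$ for equality up to tame expressions.
\end{definition}

\begin{lemma}\label{lem:tame}
A tame expression is bounded in absolute value by $C\beta E$.
\end{lemma}
\begin{proof}
For type I, use (P), H\"older's inequality and Lemma \ref{lem:interp}(a),(c).

For type II, integrate by parts as in (P). A derivative which falls on $N$ produces a term of type I, so we may assume all factors have weight at most $m+2$. Select three factors $\nabla^{j_i}k$, $i=1,2,3$. Then $j_1+j_2+j_3\leq2m+2$, and hence $\sum_i(1-\frac{j_i}{m+1})\geq1$. We can therefore choose $\sigma_i\in[0,1-\frac{j_i}{m+1}]$ with $\sum\sigma_i=1$. Estimate these three factors by (b) and the others by (a). The reciprocals of the exponents add up to $(p+1-\sum\sigma_i)/p=1$, which gives the bound $C\|k\|_\infty E$.
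\end{proof}

\section{Energy estimates}\label{sec:energy}
The purpose of this section is to prove the following estimate, in which no supremum norm of the curvature or the connection appears.

\begin{thm}\label{thm:energy}
There is a smooth function $\EE(t)\geq2$ on $[t_0,t_*)$ such that
\[
C^{-1}E\leq\EE\leq CE,\qquad|\partial_t\EE|\leq C\beta\EE .
\]
\end{thm}

Let $S=\Ric$. Let $L=-\Delta+\Rm*$ be the Lichnerowicz Laplacian, which is self--adjoint on symmetric 2--tensors. Under a variation $g'=h$ we have
\[
2S_{ij}'=Lh_{ij}+\nabla_i\nabla^lh_{lj}+\nabla_j\nabla^lh_{li}-\nabla_i\nabla_j\tr h .
\]
Taking $h=-2Nk$ and using \eqref{eq:constr}, we get the system
\begin{subequations}\label{eq:system}
\begin{align}
\partial_tk&=NS+F_1,&F_1&=-\nabla Z+Nk*k,\\
\partial_tS&=-NLk+F_2,&F_2&=Z*\nabla k+\nabla Z*k .
\end{align}
\end{subequations}
Define the symmetric bilinear forms $\BB_j$, and the variation $\TT$ of $\BB_m$, by
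\[
\BB_j(u,v)=\int_M\la L^ju,v\ra\mu_g,\qquad
\TT(h,u,v)=\frac d{d\sigma}\Big|_{\sigma=0}\BB_m[g-2\sigma h](u,v).
\]
The form $\TT$ is trilinear, and symmetric in its last two arguments.

The variations of $g^{-1}$ and $\mu_g$ are algebraic in $h$, that of the connection is of the form $\nabla h$, and that of $\Rm$ is of the form $\nabla^2h+\Rm*h$. Hence $\TT$ is a sum of integrals of $\nabla^ih*\nabla^ju*\nabla^lv*P$, where $P$ is a product, possibly empty, of curvature factors of total weight $2m-i-j-l$. For the same reason, when $\partial_t$ acts on the metric in such an integral, it inserts one factor $\nabla^i(Nk)$ and raises the weight by one. We use a dot for this part of the time derivative, as in $\dot\BB_j$ and $\dot\TT$.

Let
\[
\EE_0=\BB_m(S,S)+\BB_{m+1}(k,k),\qquad K=\TT(k,k,S)-\half\TT(S,k,k).
\]

\begin{lemma}[Normal form]\label{lem:normal}
$\partial_t\EE_0\equiv\TT(Nk,S,S)\equiv\partial_tK$.
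\end{lemma}
\begin{proof}
By \eqref{eq:system} and the self--adjointness of $L$,
\begin{align*}
\partial_t\EE_0&=2\int_M\la[L^m,N]S,Lk\ra\mu_g+2\BB_m(F_2,S)+2\BB_{m+1}(F_1,k)\\
&\quad+\dot\BB_{m+1}(k,k)+\TT(Nk,S,S).
\end{align*}
In the first two terms $N$ is always differentiated, so they are of type I. In the third and fourth, each summand either contains a derivative of $N$, or contains $N$ and three $k$--factors. This proves the first relation.

In $\partial_tK$, the terms involving $\dot\TT$, $\partial_tS$ or $F_1$ are tame for the same reason. The remaining terms give
\[
\partial_tK\equiv\TT(NS,k,S)+\TT(k,NS,S)-\TT(S,NS,k),
\]
where the symmetry of $\TT$ has cancelled the coefficient $\half$. Moving $N$ from one argument of $\TT$ to another produces only terms of type I. Therefore
\[
\TT(NS,k,S)\equiv\TT(S,k,NS)=\TT(S,NS,k),
\]
and $\partial_tK\equiv\TT(k,NS,S)\equiv\TT(Nk,S,S)$.
\end{proof}

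\begin{proof}[Proof of Theorem \ref{thm:energy}]
Lemma \ref{lem:small} gives $K=o(E)$. After partial integration and commutation of derivatives it also gives
\[
\EE_0=\|\nabla^mS\|_2^2+\|\nabla^{m+1}k\|_2^2+o(E).
\]
The Bianchi identities imply $\Delta\Rm=\nabla^2S+\Rm*\Rm$ in schematic form. Hence
\[
\|\nabla^m\Rm\|_2^2=-\int\la\nabla^{m-1}\Delta\Rm,\nabla^{m-1}\Rm\ra+o(E)=\int\nabla^mS*\nabla^m\Rm+o(E),
\]
so that $\|\nabla^m\Rm\|_2^2\leq C\|\nabla^mS\|_2^2+o(E)$. For a large constant $C_*$, the function $\EE=\EE_0-K+C_*$ is thus comparable to $E$. By Lemma \ref{lem:normal} its derivative is tame, and Lemma \ref{lem:tame} applies.
\end{proof}

\section{The gradient of the Lapse}\label{sec:lapse}
In this section we eliminate $\nabla N$ from the energy estimate.

\begin{thm}\label{thm:lapse}
$\|\nabla N\|_\infty^2\leq C\|k\|_\infty^2\log(1+E)$ on $[t_0,t_*)$.
\end{thm}

If $\Ric\geq0$, the Bochner formula makes the averages of $|\nabla u|^2$, for $u$ harmonic, monotone in the radius. We show that \eqref{eq:evol-k} can take the place of this curvature condition. At each radius, approximate monotonicity holds at some earlier time, and it can be carried forward to the present time at a cost which is controlled by $\int\|k\|_\infty$.

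\subsection{Elliptic preliminaries}
Let $\eps$ be small, depending only on $n$, and put
\[
a(s)=\|k(s)\|_\infty+r_\eps^{-1}.
\]
Choose $t_1\in[t_\eps,t_*)$ with $\kappa=\int_{t_1}^{t_*}a\,ds\leq1$. We will later require $\kappa$ to be smaller. For this reason it is important that in the proof below, $C$ depends only on $n$ and $N_0$. Constants which may depend on $m$, $t_1$ and the solution are denoted $C_1$.

Fix $t\in(t_1,t_*)$ and $x_0\in M$, and work in the chart \eqref{eq:close} centered at $x_0$. Let $\gamma^{ij}=\sqrt{\det g}\,g^{ij}$, and let $D=B_1\setminus\overline{B_{1/20}}$. For $\eps$ small, the Calder\'on--Zygmund estimates hold for the equation
\[
\partial_i(\gamma^{ij}\partial_jw)=\partial_iF^i+F^0,
\]
by perturbation from the flat Laplacian \cite{Me}. We use them in two forms. If $\Omega$ is $B_1$ or $D$ and $w$ vanishes on $\partial\Omega$, then
\begin{equation}\label{eq:CZ}
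\|w\|_{W^{1,q}(\Omega)}\leq C(\|F\|_{L^q(\Omega)}+\|F^0\|_{L^\infty(\Omega)}),\qquad q=\tfrac53,\ 10 .
\end{equation}
Without boundary conditions, for fixed $\Omega'\Subset\Omega$,
\begin{equation}\label{eq:CZint}
\|\partial w\|_{L^{10}(\Omega')}\leq C(\|w\|_{L^2(\Omega)}+\|F\|_{L^{10}(\Omega)}+\|F^0\|_{L^\infty(\Omega)}).
\end{equation}
The constants in these two estimates depend only on $n$ and the domains.

Extend $\gamma^{ij}(t)$ to $\R^n$ by $\delta^{ij}$. Let $G$ be the fundamental solution with pole at the origin, normalized to have the same flux as $|x|^{2-n}$. Put $b=G^{-1/(n-2)}$.

\begin{lemma}\label{lem:green}
Given $\eta\in(0,1)$, if $\eps$ is small enough then for all $r\leq r_\eps$ the function $b_r(x)=r^{-1}b(rx)$ satisfies, on $D$ and with respect to the rescaled metric,
\[
\tfrac9{10}|x|\leq b_r\leq\tfrac{11}{10}|x|,\qquad\|\nabla b_r\|_{L^{10}}\leq C,\qquad\big\||\nabla b_r|^2-1\big\|_{L^2}\leq\eta .
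\]
\end{lemma}
\begin{proof}
The class of coefficients is dilation invariant, so it suffices to treat $r=1$. By \cite{LSW}, $G$ is comparable to $|x|^{2-n}$ with constants depending only on $n$. Consider a sequence of coefficients with $\eps\to0$. By the De Giorgi and Caccioppoli estimates, the functions $G$ subconverge away from the origin, locally uniformly and weakly in $H^1_{\rm loc}$. The limit is harmonic, is bounded by $C|x|^{2-n}$, and has the prescribed flux, so it equals $|x|^{2-n}$. Applying \eqref{eq:CZint} to $G-|x|^{2-n}$ gives convergence in $W^{1,10}(D)$.
\end{proof}

Fix a smooth function $0\leq\zeta\leq1$, supported in $(\frac13,\frac34)$ and equal to $1$ on $[\frac25,\frac7{10}]$. For $j\geq0$ let $r_j=4^{-j-1}/a(t)$, and define at time $t$
\begin{align*}
W_j&=r_j^{-n}\int\zeta(b/r_j)|\nabla b|^2|\nabla N|^2\mu_g,\\
U_j&=a(t)^2+\Big(r_j^{-n}\int_{B_{r_j}}|\nabla N|^{10}\mu_g\Big)^{1/5}.
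\end{align*}

The next three lemmas are proved at a fixed scale $r=r_j$. There we replace $(s,x,g,k)$ by $(s/r,x/r,r^{-2}g,r^{-1}k)$ and keep $N$. This preserves \eqref{eq:evol} and \eqref{eq:close}, and replaces the right hand side of \eqref{eq:lapse} by $r^2\leq1$. The function $a$ is replaced by $\tilde a=ra$, and its time integral is unchanged. The rescaled chart contains $B_4$.

We also put $u(x)=r^{-1}N(t,rx)$, whose gradient in the rescaled metric has the same length as the original $\nabla N$. By \eqref{eq:lapse} and \eqref{eq:maxprin}, in the original variables,
\begin{equation}\label{eq:potential}
|\Delta N|\leq a^2N .
\end{equation}
Therefore $|\Delta u|\leq Cra(t)^2\leq C4^{-j}a(t)$.

\begin{lemma}\label{lem:UW}
$W_0\leq CU_0\leq Ca(t)^2$, and $U_{j+1}\leq C(W_j+a(t)^2)+\half U_j$.
\end{lemma}
\begin{proof}
For $j=0$ we have $|u|\leq Ca(t)$. The first assertion then follows from \eqref{eq:CZint}, Lemma \ref{lem:green} and H\"older's inequality.

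Let $\Sigma=B_{3/5}\setminus B_{1/2}$. Apply the Caccioppoli inequality to $u$ minus its mean over $\Sigma$, with a cutoff whose gradient is supported in $\Sigma$. Together with the Poincar\'e inequality, this gives
\[
\int_{B_{1/2}}|\nabla u|^2\leq C(n)\int_\Sigma|\nabla u|^2+Ca(t)^2 .
\]
On $\Sigma$ we have $\zeta(b_r)=1$, so Lemma \ref{lem:green} gives $\int_\Sigma|\nabla u|^2\leq W_j+C(n)\eta U_j$. Now apply \eqref{eq:CZint}, with $B_{1/4}\Subset B_{1/2}$, to $u$ minus its mean. The second assertion follows once $\eta=\eta(n)$ is small. This fixes $\eps$.
\end{proof}

The Lapse at earlier times is not known to be bounded away from zero. We therefore measure time along the normal curve through $x_0$. In the original variables, put
\[
\nu(s)=N(s,x_0),\qquad\ell(s)=\int_s^t\nu(s')\,ds'.
\]

\begin{lemma}\label{lem:earlier}
There is an $\alpha=\alpha(n)\in(0,1)$ such that for $s\in[t_1,t]$, in the rescaled variables,
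\begin{align}
\|Nk\|_{L^2(B_1)}&\leq C,\label{eq:Nk1}\\
\|Nk\|_{L^2(B_1)}&\leq C\nu\tilde a\qquad\text{if }\tilde a\leq\tfrac14,\label{eq:Nk2}\\
\|N-\nu\|_{H^1(B_1)}&\leq C(\tilde a+\nu\tilde a^\alpha).\label{eq:Nosc}
\end{align}
\end{lemma}
\begin{proof}
Multiply the Lapse equation by $\xi^2N$, where $\xi$ is a cutoff supported in $B_2$, and integrate. This gives $\int_{B_1}(|\nabla N|^2+N^2|k|^2)\leq C$. We obtain \eqref{eq:Nk1}, and also \eqref{eq:Nosc} when $\tilde a>\frac14$.

Suppose $\tilde a\leq\frac14$. The ball $B_{1/\tilde a}$ lies in the chart, and on it $|\Delta N|\leq\tilde a^2N$ by \eqref{eq:potential}. The Harnack inequality and the H\"older estimate \cite[Theorems 8.20, 8.22]{GT}, applied at the scale $1/\tilde a$, give $N\leq C\nu$ and $|N-\nu|\leq C\nu\tilde a^\alpha$ on $B_2$. The first bound gives \eqref{eq:Nk2}. The second, with the Caccioppoli inequality, gives \eqref{eq:Nosc}.
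\end{proof}

\subsection{Approximate monotonicity}
\begin{lemma}\label{lem:step}
Let $0<\lambda\leq1$. In the original variables, define
\[
I_j'=\{s\in[t_1,t]:r_ja(s)>\tfrac14\},\qquad I_j''=\{s\in[t_1,t]:\lambda r_j\leq\ell(s)\leq r_j/\lambda\}.
\]
Then $W_{j+1}\leq W_j+C\theta_jU_j$, where
\[
\theta_j=4^{-j}+\lambda^\alpha+r_j^2\|\Ric(t_1)\|_\infty+\frac{|I_j'|}{r_j}+\int_{I_j''}a\,ds .
\]
\end{lemma}
\begin{proof}
We work in the rescaled variables, and write $U=U_j$ and $\tilde\ell=\ell/r$.

\smallskip\noindent{\em Step 1. Test functions.} Let
\[
\phi(\varrho)=\int_\varrho^\infty y^{1-n}\int_y^{4y}\zeta(\sigma)\sigma^{n-1}d\sigma\,dy .
\]
Then $\phi\geq0$, $\phi$ is constant for $\varrho\leq\frac1{12}$ and zero for $\varrho\geq\frac34$, and
\[
\phi''+\frac{n-1}\varrho\phi'=\zeta(\varrho)-4^n\zeta(4\varrho).
\]
Put $\Phi(y)=\phi(y^{-1/(n-2)})$, so that $\Phi'$ has compact support in $(0,\infty)$.

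For $s\in[t_1,t]$, let $u_s$ be the $g(s)$--harmonic function on $B_1$ which equals $u$ on $\partial B_1$. Let $v_s>0$ be the $g(s)$--harmonic function on $D$ which equals $b_r^{2-n}$ on $\partial D$. By Lemma \ref{lem:green}, $b_r<\frac1{12}$ on the inner boundary of $D$ and $b_r>\frac34$ on the outer boundary. Hence $\Psi_s=\Phi(v_s)$, extended by a constant to $B_{1/20}$, is smooth, nonnegative and compactly supported in $B_1$. Moreover
\[
\Delta\Psi_s=\Phi''(v_s)|\nabla v_s|^2 .
\]
Here and below, all operators and integrals are those of $g(s)$. Define
\[
H(s)=\int|\nabla u_s|^2\Delta\Psi_s,\qquad Y(s)=\int\Psi_s\,k(\nabla u_s,\nabla u_s).
\]
Applying \eqref{eq:CZ} to $u_s-u$ and $v_s-b_r^{2-n}$ gives
\begin{equation}\label{eq:L10}
\|\nabla u_s\|_{L^{10}}\leq CU^{1/2},\qquad\|\nabla v_s\|_{L^{10}}\leq C .
\end{equation}
At time $t$ we have $v_t=b_r^{2-n}$, so that $\Delta\Psi_t=(\zeta(b_r)-4^n\zeta(4b_r))|\nabla b_r|^2$. Thus $W_j-W_{j+1}=\int|\nabla u|^2\Delta\Psi_t$. By \eqref{eq:CZ}, $\|\nabla(u-u_t)\|_{L^{10}}\leq C4^{-j}a(t)$, and therefore
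\begin{equation}\label{eq:HW}
|H(t)-(W_j-W_{j+1})|\leq C4^{-j}U .
\end{equation}

\smallskip\noindent{\em Step 2. Time derivatives.} The function $\partial_su_s$ vanishes on $\partial B_1$ and satisfies
\[
\partial_i(\gamma^{il}\partial_l\partial_su_s)=-\partial_i(\partial_s\gamma^{il}\,\partial_lu_s),\qquad|\partial_s\gamma|\leq C|Nk|,
\]
and similarly for $\partial_sv_s$ on $D$. Since $\half+\frac1{10}=\frac35$, \eqref{eq:CZ} and \eqref{eq:L10} give
\begin{equation}\label{eq:dots}
U^{-1/2}\|\partial_su_s\|_{W^{1,5/3}}+\|\partial_sv_s\|_{W^{1,5/3}}\leq C\|Nk\|_{L^2(B_1)}.
\end{equation}
Each term of $\partial_sH$ is bounded by the integral of one of $|Nk|$, $|\partial_sv_s|$, $|\nabla\partial_sv_s|$, $|\nabla\partial_su_s|$, times at most four of the gradients in \eqref{eq:L10}. H\"older's inequality gives
\begin{equation}\label{eq:dH}
|\partial_sH|\leq CU\|Nk\|_{L^2(B_1)} .
\end{equation}

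Next, $|Y|\leq C\tilde aU$. When differentiating $Y$ we use \eqref{eq:evol-k}. In the terms other than those containing $\Ric$ or $\nabla^2N$, we bound one factor $k$ by $\tilde a$, and estimate the rest by \eqref{eq:L10}, \eqref{eq:dots} and \eqref{eq:Nk1}. This yields
\begin{equation}\label{eq:dY0}
\partial_sY\leq\int\Psi_s\,(N\Ric-\nabla^2N)(\nabla u_s,\nabla u_s)+C\tilde aU .
\end{equation}
Let $f=|\nabla u_s|^2$. The Bochner formula gives $\Ric(\nabla u_s,\nabla u_s)\leq\half\Delta f$, so
\[
\int\Psi_sN\Ric(\nabla u_s,\nabla u_s)\leq\int f\Big(\half N\Delta\Psi_s+\la\nabla N,\nabla\Psi_s\ra+\half\Psi_s\Delta N\Big).
\]
The tensor $\Theta=du_s\otimes du_s-\half fg$ is divergence free, so
\[
\int\Psi_s\nabla^2N(\nabla u_s,\nabla u_s)=-\int\Theta(\nabla N,\nabla\Psi_s)+\half\int f\,\Psi_s\Delta N .
\]
The terms with $\Delta N$ cancel in \eqref{eq:dY0}. Write $N=\nu+(N-\nu)$. By \eqref{eq:L10}, both $f\Delta\Psi_s$ and $f\nabla\Psi_s$ are bounded by $CU$ in $L^2$. Using \eqref{eq:Nosc}, we conclude that
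\begin{equation}\label{eq:dY}
\partial_sY\leq\half\nu H+CU(\tilde a+\nu\tilde a^\alpha).
\end{equation}

\smallskip\noindent{\em Step 3. A good earlier time.} Let $I=\{s\in[t_1,t]:\tilde\ell(s)\leq1/\lambda\}$. We claim that there is an $s_0\in I$ with
\begin{equation}\label{eq:good}
H(s_0)\geq-CU\big(\lambda^\alpha+r^2\|\Ric(t_1)\|_\infty\big),
\end{equation}
where the norm of $\Ric$ is that of the original metric. If $t_1\in I$, take $s_0=t_1$. Then \eqref{eq:good} follows from
\[
H=\int\Psi_s\Delta f\geq2\int\Psi_s\Ric(\nabla u_s,\nabla u_s).
\]

Otherwise $\tilde\ell$ maps $I$ onto $[0,1/\lambda]$. Let $\chi=\min(\lambda\tilde\ell,1-\lambda\tilde\ell)$. This function vanishes at the endpoints of $I$, and satisfies $|\partial_s\chi|\leq\lambda\nu$ and $\int_I\chi\nu=1/(4\lambda)$. Since $\int_I\tilde a\leq1$ and $\nu\leq N_0$,
\begin{gather*}
\Big|\int_I\chi\,\partial_sY\Big|=\Big|\int_IY\partial_s\chi\Big|\leq CU,\\
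\int_I\nu\tilde a^\alpha\leq\Big(\int_I\nu\Big)^{1-\alpha}\Big(\int_I\nu\tilde a\Big)^\alpha\leq C\lambda^{\alpha-1}.
\end{gather*}
Multiplying \eqref{eq:dY} by $\chi$ and integrating gives $\int_I\chi\nu H\geq-CU\lambda^{\alpha-1}$. Hence $\max_IH\geq-CU\lambda^\alpha$, which proves the claim.

\smallskip\noindent{\em Step 4. Return to time $t$.} By \eqref{eq:dH},
\[
H(t)\geq H(s_0)-CU\int_I\|Nk\|_{L^2(B_1)}\,ds .
\]
We split $I$ into three parts, and express their contributions to this integral in the original variables. The times with $\tilde a>\frac14$ contribute at most $C|I_j'|/r$, by \eqref{eq:Nk1}. The times with $\tilde a\leq\frac14$ and $\tilde\ell<\lambda$ contribute at most $C\lambda$, by \eqref{eq:Nk2}. The remaining times belong to $I_j''$, and contribute at most $C\int_{I_j''}a\,ds$. Together with \eqref{eq:HW} and \eqref{eq:good}, this proves the Lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lapse}]
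Let $J\geq2$ be an integer, and take $\lambda=J^{-1/\alpha}$. For fixed $s$, the sum of $1/r_j$ over those $j$ with $s\in I_j'$ is at most $Ca(s)$. Also, $s$ belongs to at most $1+\log_4(\lambda^{-2})\leq C\log J$ of the sets $I_j''$. Therefore
\[
\sum_{j<J}\theta_j\leq C_1+C\kappa\log J .
\]
Let $V_j=a(t)^2+\max_{i\leq j}W_i$. By Lemma \ref{lem:UW} and induction, $V_0\leq Ca(t)^2$ and $U_j\leq CV_j$. By Lemma \ref{lem:step}, $V_{j+1}\leq(1+C\theta_j)V_j$. It follows that $U_J\leq C_1a(t)^2J^{C\kappa}$. The constant $C$ in the exponent does not depend on $t_1$, so we may now fix $t_1$ such that $C\kappa\leq1$. Then
\begin{equation}\label{eq:UJ}
U_J\leq C_1a(t)^2J .
\end{equation}

Let $x_0$ be a point where $|\nabla N(t)|$ is maximal. We may assume $\|\nabla N\|_\infty\geq a(t)$, so that $\beta\leq2\|\nabla N\|_\infty$. Note that $n/p<\half$ and $r_J\leq4^{-J}$. By the Morrey and Kato inequalities and Lemma \ref{lem:interp}(c), the oscillation of $|\nabla N|$ on $B_{r_J}$ is at most
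\[
C_1r_J^{1-n/p}\|\nabla^2N\|_p\leq C_12^{-J}E^{1/p}\|\nabla N\|_\infty .
\]
We can choose $J\leq C_1\log(1+E)$ so that this is at most $\half\|\nabla N\|_\infty$. Then $\|\nabla N\|_\infty^2\leq CU_J$. Since $a\leq C_1\|k\|_\infty$, \eqref{eq:UJ} gives the result for $t>t_1$. On $[t_0,t_1]$ it holds by smoothness.
\end{proof}

\section{Continuation}\label{sec:cont}
\subsection{Extension of the foliation}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Theorems \ref{thm:energy} and \ref{thm:lapse} give
\[
\partial_t\log\EE\leq C\|k\|_\infty(\log\EE)^{1/2}.
\]
By \eqref{eq:hyp}, $E$ is bounded on $[t_0,t_*)$, and this is true for every $m\geq n$. Lemma \ref{lem:interp}(a) then bounds each $\nabla^j\Rm$ and $\nabla^jk$ in every $L^q$, $q<\infty$, and hence in $L^\infty$ by the Kato and Sobolev inequalities. In particular $N$ is bounded away from zero by \eqref{eq:maxprin}. Moreover $\beta$ is bounded by Theorem \ref{thm:lapse}, and all $\nabla^jN$ are bounded by Lemma \ref{lem:interp}(c).

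Thus all covariant derivatives of $\partial_tg$ and $\partial_tk$ are bounded. As in \cite[\S14]{Ha}, $(g,k)$ converges in $C^\infty$ to a pair $(g_*,k_*)$, which satisfies \eqref{eq:constr} with $t=t_*$. The operator $-\Delta+|k_*|^2$ is invertible because $t_*\neq0$. Using \eqref{eq:lapse} and \eqref{eq:evol} alternately, we see that $(g,k,N)$ is smooth on $[t_0,t_*]\times M$, and that all its time derivatives at $t_*$ are determined by $(g_*,k_*)$.

By the theorem of Choquet-Bruhat \cite{CB}, $(g_*,k_*)$ is induced on a hypersurface in a smooth vacuum spacetime. The linearization of the mean curvature of normal graphs over this hypersurface is $-\Delta+|k_*|^2$. The implicit function theorem gives a smooth family of graphs with $\tr k=t$, for $t$ near $t_*$. Their normal velocity at $t_*$ solves \eqref{eq:lapse} and is therefore positive, so they form a foliation. In coordinates transported along the normals, we obtain a solution of \eqref{eq:evol}--\eqref{eq:lapse} near $t_*$. It has the same Taylor series in time at $t_*$ as the given solution, so the two join smoothly.
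\end{proof}

\subsection{Spatial harmonic coordinates}
Finally we return to the setting of \cite{AM}. Let $M$ be orientable, and let $\hat g$ be a fixed smooth metric of negative sectional curvature. The Shift $X$ is now determined by requiring the identity map $(M,g)\to(M,\hat g)$ to be harmonic. Let $\Lambda[g]$ be the least $\Lambda$ with $\Lambda^{-1}g\leq\hat g\leq\Lambda g$.

According to \cite[Theorems 3.1 and 5.1]{AM}, at an endpoint of the maximal existence interval which is different from $0$ and $-\infty$, the quantity
\begin{equation}\label{eq:AM}
\Lambda[g]+\|N\|_\infty+\|N^{-1}\|_\infty+\|X\|_\infty+\|\hat\nabla(g,N,X)\|_\infty+\|k\|_\infty
\end{equation}
is unbounded. For smooth data this can be improved as follows.

\begin{thm}\label{thm:CMCSH}
Let $(T_-,T_+)$ be the maximal existence interval in this gauge, for smooth data satisfying the constraint and gauge conditions at a time $t_0<0$. If $T_+<0$, then
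\[
\int_{t_0}^{T_+}\|k\|_\infty\,dt=\infty\qquad\text{or}\qquad\limsup_{t\nearrow T_+}\Lambda[g]=\infty .
\]
The analogous statement holds at $T_-$ if $T_->-\infty$.
\end{thm}
\begin{proof}
Suppose both quantities are finite. Let $\varphi_t$ be the flow of $-X$ starting at $t_0$. Then $\varphi_t^*(g,k,N)$ solves \eqref{eq:evol}--\eqref{eq:lapse}, and by Theorem \ref{thm:main} it is smooth up to $T_+$, with positive Lapse.

The maps $\varphi_t:(M,\varphi_t^*g)\to(M,\hat g)$ are harmonic, and their differentials and inverse differentials are bounded in terms of $\Lambda[g]$. By elliptic regularity, $\varphi_t$ and $\varphi_t^{-1}$ are bounded in every $C^j$. Hence so are $g$, $k$, $N$ and $N^{-1}$.

The Shift solves a linear elliptic system whose coefficients and right hand side are built from these quantities. Its operator $P$ satisfies $\|X\|_2\leq C(\Lambda[g])\|PX\|_2$ by \cite[proof of Lemma 5.2]{AM}. Thus $X$ is bounded in every $C^j$. It follows that \eqref{eq:AM} is bounded, which is a contradiction. The argument at $T_-$ is the same.
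\end{proof}

\begin{remark}
If only the second alternative in Theorem \ref{thm:CMCSH} occurs, then it is the spatial coordinates alone which fail. By Theorem \ref{thm:main}, the spacetime and its CMC foliation continue past $T_+$.
\end{remark}

\end{document}
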